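\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\title{The Nielsen--Schreier theorem implies choice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\dom}{dom}
\newcommand{\axiom}[1]{\mathsf{#1}}
\newcommand{\ZF}{\axiom{ZF}}
\newcommand{\ZFA}{\axiom{ZFA}}
\newcommand{\AC}{\axiom{AC}}
\newcommand{\DC}{\axiom{DC}}
\newcommand{\MC}{\axiom{MC}}
\newcommand{\HB}{\axiom{HB}}
\newcommand{\SP}{\axiom{SP}}
\newcommand{\sG}{\mathscr G}
\newcommand{\bv}[1]{[\![#1]\!]}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{quest}[thm]{Question}

\begin{document}

\begin{abstract}
We show in $\ZF$ that the Nielsen--Schreier theorem, which says that subgroups of free groups are free, is equivalent to the Axiom of Choice. This answers a question of Howard from 1985. More precisely, we attach to every equivalence relation a normal subgroup of a free group that is free exactly when the relation has a transversal. The corresponding theorems for free Lie algebras and free associative algebras over any fixed field are also equivalent to choice, and so is the Hahn--Banach--Kantorovich extension theorem. Finally, whenever choice fails, there is a forcing that violates both choice for pairs and the scalar Hahn--Banach theorem.
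\end{abstract}

\maketitle

\section{Introduction}

Bases, transversals and linear extensions are usually built by recursion along a well-ordering, and one would like to know when the well-ordering can be recovered from the result. On the real line it often cannot. A Hamel basis may exist while $\mathbb R$ is not well-orderable \cite{BSWY}. Schilhan \cite{Schilhan} proved much more: without a well-ordering of $\mathbb R$, every projective hypergraph on the reals may have a maximal independent set. He went on to ask how far existence principles of this kind can be pushed before a well-ordering appears. For a theorem about structures of arbitrary size, this is the question whether it implies the \emph{Axiom of Choice}, $\AC$. Blass \cite{Blass} showed that the existence of bases in all vector spaces does, and it was recently shown that any one field suffices \cite{Fixed}.

The non-commutative counterpart of a Hamel basis is a basis of a free group. Here the fundamental existence result is the \emph{Nielsen--Schreier theorem} \cite{Schreier}: every subgroup of a free group is free. L\"auchli \cite{Lauchli} showed in 1962 that some choice is needed to prove it. Howard \cite{Howard} raised the question whether it is equivalent to $\AC$. He proved that it implies choice for families of finite sets, and that a strengthened version, which puts additional requirements on the basis, implies $\AC$. Kleppmann \cite{Kleppmann} showed that the theorem does not follow from the statement that every set can be linearly ordered, and he too derived $\AC$ from a stronger variant. To our knowledge the question has remained open for the theorem itself.

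The purpose of this paper is to answer it, and to determine the strength of several other classical theorems along the way. Our main result is the following.

\begin{thm}[$\ZF$]\label{thm:main1}
Let $K$ be any field. The following are equivalent:
\begin{enumerate}
\item The Axiom of Choice.
\item Every subgroup of a free group is free.
\item The kernel of every homomorphism between free groups is free.
\item Every subalgebra of a free Lie algebra over $K$ is free.
\item Every right ideal of a free associative algebra over $K$ is a free right module.
\end{enumerate}
\end{thm}

Item (4) is the Shirshov--Witt theorem \cite{Shirshov,Witt} and (5) is due to Cohn \cite{Cohn}. For groups, the proof is short and loses no information. Write $F(X)$ for the free group on $X$. Given an equivalence relation $E$ on $X$ and two new letters $a,b$, consider the homomorphism
$$\pi_E\colon F(X\cup\{a,b\})\to F(X/E),\qquad x\mapsto [x]_E,\quad a,b\mapsto 1,$$
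and let $N_E$ be its kernel. A basis of $N_E$ turns each fibre of $\pi_E$ into a tree. The two extra letters act on that tree and single out one of its vertices.

This also locates the Nielsen--Schreier theorem for the continuum. It is exactly the \emph{continuum splitting property} $\SP(\mathbb R)$ of \cite{Schilhan}, which says that every equivalence relation on $\mathbb R$ has a transversal.

\begin{thm}[$\ZF$]\label{thm:main2}
\leavevmode
\begin{enumerate}
\item For any equivalence relation $E$, the group $N_E$ is free iff $E$ has a transversal.
\item Every subgroup of $F(\mathbb R)$ is free iff $\SP(\mathbb R)$ holds.
\item There is a Borel normal subgroup of $F(\mathbb R)$ that is free iff there is a Vitali set.
\item It is consistent relative to $\ZF$ that every projective subgroup of $F(\mathbb R)$ is free, $\DC_{\omega_1}$ holds and $\mathbb R$ cannot be well-ordered.
\end{enumerate}
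\end{thm}

Next we turn from bases to extensions. The Hahn--Banach theorem is strictly weaker than $\AC$, since it follows from the Boolean prime ideal theorem \cite{LosRyll,HalpernLevy}. Kantorovich \cite{Kantorovich} observed that the usual proof still works when $\mathbb R$ is replaced by any Dedekind complete vector lattice. The norm-preserving case is the extension theorem of Goodner \cite{Goodner} and Nachbin \cite{Nachbin}. It turns out that this replacement raises the strength all the way to $\AC$.

\begin{thm}[$\ZF$]\label{thm:main3}
The following are equivalent:
\begin{enumerate}
\item The Axiom of Choice.
\item If $W$ is a real vector space, $D$ a Dedekind complete vector lattice and $\rho\colon W\to D$ sublinear, then every linear map into $D$ that is defined on a subspace of $W$ and dominated by $\rho$ extends to a linear map on $W$ dominated by $\rho$.
\item If $D$ is a Dedekind complete vector lattice with a strong unit, equipped with the order unit norm, then every bounded operator from a subspace of a real normed space into $D$ extends to the whole space with the same norm.
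\end{enumerate}
\end{thm}

The same method has a consequence for forcing. While $\AC$ is preserved by generic extensions, Monro \cite{Monro} gave examples of models in which weak forms of it can be destroyed; see also \cite{KaragilaSchilhan}. We show that for two of these forms, every model of $\ZF+\neg\AC$ has a forcing that makes them fail.

\begin{thm}[$\ZF$]\label{thm:main4}
If $\AC$ fails, then there is a complete Boolean algebra which forces that choice for pairs and the Hahn--Banach theorem both fail. Thus $\AC$ holds iff choice for pairs holds in every generic extension, iff the Hahn--Banach theorem holds in every generic extension.
\end{thm}

Section~\ref{sec:bases} contains the constructions for the first two theorems and Section~\ref{sec:sel} those for the last two. The two sections can be read independently.

\section{Preliminaries}

We work in $\ZF$ throughout. $\ZFA$ denotes set theory with atoms.

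\subsection{Weak choice principles}

A \emph{transversal} for an equivalence relation is a set that contains exactly one element of each class. $\AC$ is equivalent to the statement that every equivalence relation has a transversal.

\begin{definition}
A \emph{finite selection} for a family $\langle Y_i:i\in I\rangle$ is a family $\langle S_i:i\in I\rangle$ of non-empty finite sets $S_i\subseteq Y_i$. The axiom of \emph{multiple choice}, $\MC$, says that every family of non-empty sets has a finite selection.
\end{definition}

As usual, it is enough to consider pairwise disjoint families. $\AC_2$ is the statement that every family of two-element sets has a choice function. $\HB$ is the statement that every sublinear functional on a real vector space dominates a linear functional.

\subsection{Free groups and trees}

We identify elements of $F(X)$ with reduced words and write $|w|$ for the length of $w$. A group is \emph{free} if it has a \emph{basis}, i.e.\ a subset $B$ such that each element of the group is represented by a unique reduced word over $B$.

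A \emph{Schreier transversal} for $H\leq F(X)$ is a set of reduced words that is closed under initial segments and contains exactly one element $t_Q$ of each right coset $Q$ of $H$. We need two standard facts. Their usual proofs only manipulate finite words and finite paths, and use no choice.

\begin{lemma}[Schreier \cite{Schreier}, also see {\cite[Section I.3]{LyndonSchupp}}]\label{lem:schreier}
If $H\leq F(X)$ has a Schreier transversal, then $H$ is free. A basis is given by the non-trivial elements $t_Q\,x\,t_{Qx}^{-1}$, where $Q$ is a right coset and $x\in X$.
\end{lemma}

\begin{lemma}[Tits, see {\cite[Section I.6.4]{Serre}}]\label{lem:axis}
Let $g$ be an automorphism of a tree that fixes no vertex and inverts no edge. Let $m\geq 1$ be the least distance by which $g$ moves a vertex. Then the vertices that are moved by exactly $m$ form a two-sided infinite path, the \emph{axis} of $g$, on which $g$ acts as a translation by $m$.
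\end{lemma}

The next lemma records how much choice goes into the usual proof of the Nielsen--Schreier theorem. For $H\leq F(X)$ and $v,w\in F(X)$, let $v\sim_H w$ iff $Hv=Hw$ and $|v|=|w|$.

\begin{lemma}\label{lem:upper}
If $\sim_H$ has a transversal, then $H$ is free.
\end{lemma}

\begin{proof}
For a right coset $Q$, let $n(Q)$ be the least length of a word in $Q$, and let $w_Q\in Q$ be the word of this length that lies in the given transversal. We define $t_Q\in Q$ of length $n(Q)$ by recursion on $n(Q)$. Let $t_H=1$. If $n(Q)>0$, write $w_Q=v\xi$, where $\xi$ is the last letter. Then $n(Hv)=n(Q)-1$ and we let $t_Q=t_{Hv}\xi$. This is a word with $n(Q)$ letters that represents an element of $Q$, so it is reduced. The words $t_Q$ form a Schreier transversal and Lemma~\ref{lem:schreier} applies.
\end{proof}

\subsection{Vector lattices}

A vector lattice $D$ is \emph{Dedekind complete} if every non-empty subset that is bounded above has a supremum. An element $\mathbf 1\geq 0$ is a \emph{strong unit} if every $d\in D$ satisfies $|d|\leq r\mathbf 1$ for some real $r\geq 0$. When $D$ is Dedekind complete there is a least such $r$, the \emph{order unit norm} of $d$.

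We need a well-known example, and we describe it in a way that avoids the Baire category theorem. Let $\Omega$ be a non-empty topological space and $f\colon\Omega\to\mathbb R$ bounded. Call $f$ \emph{cliquish} if for every $\varepsilon>0$, every non-empty open set contains a non-empty open set on which $f$ has oscillation at most $\varepsilon$. Call $f$ \emph{null} if $\{|f|>\varepsilon\}$ is nowhere dense for every $\varepsilon>0$. The cliquish functions form a vector lattice under the pointwise operations, and the null functions form an order ideal in it.

\begin{definition}
$D(\Omega)$ is the vector lattice of cliquish functions modulo null functions. Thus $[f]\leq[g]$ iff $\{f-g>\varepsilon\}$ is nowhere dense for every $\varepsilon>0$. The class $\mathbf 1$ of the constant function $1$ is a strong unit. For clopen $U\subseteq\Omega$, we write $\mathbf 1_U$ for the class of the characteristic function of $U$.
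\end{definition}

\begin{lemma}[Folklore]\label{lem:complete}
$D(\Omega)$ is Dedekind complete.
\end{lemma}

\begin{proof}
For bounded $f$, let $f_*(z)=\sup_U\inf f''U$ and $f^*(z)=\inf_U\sup f''U$, where $U$ ranges over the open neighbourhoods of $z$. Then $f_*$ is lower semicontinuous, $f^*$ is upper semicontinuous and $f_*\leq f\leq f^*$. If $f$ is cliquish, then $f^*-f_*$ is null, so $[f_*]=[f]=[f^*]$.

If $[f]\leq[g]$, then $f_*\leq g^*$ everywhere. Namely, $\{f_*-g^*>\varepsilon\}$ is an open subset of the nowhere dense set $\{f-g>\varepsilon\}$. Also, a bounded lower semicontinuous function $s$ is cliquish, since for non-empty open $U$ the set $\{z\in U:s(z)>\sup s''U-\varepsilon\}$ is non-empty and open.

Now let $\mathcal S\subseteq D(\Omega)$ be non-empty and bounded above. Let $s$ be the pointwise supremum of all $f_*$ with $[f]\in\mathcal S$. Then $s\leq g^*$ for every upper bound $[g]$ of $\mathcal S$. So $s$ is bounded and lower semicontinuous, and $[s]$ is the least upper bound of $\mathcal S$.
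\end{proof}

We say that $[f]\geq r$ \emph{on} an open set $U$ if $\{z\in U:f(z)<r-\varepsilon\}$ is nowhere dense for every $\varepsilon>0$, and similarly for $\leq$. This does not depend on the representative $f$.

\subsection{Previous results}

The following is where the Axiom of Foundation enters.

\begin{thm}[see {\cite[Theorems 9.1 and 9.2]{Jech}}]\label{thm:mc}
$\MC$ implies $\AC$ in $\ZF$, but not in $\ZFA$.
\end{thm}

The next result is only used for Theorem~\ref{thm:main2}(4).

\begin{thm}[{\cite[Theorem 1.3]{Schilhan}}]\label{thm:schilhan}
It is consistent relative to $\ZF$ that $\DC_{\omega_1}$ holds, $\mathbb R$ cannot be well-ordered and every projective hypergraph on the reals has a maximal independent set. In particular, every projective equivalence relation on $\mathbb R$ then has a transversal.
\end{thm}

\section{Transversals from bases}\label{sec:bases}

\subsection{Free groups}

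Subgroups defined from a partition of the generators were already used in \cite{Howard} and \cite{Kleppmann}. What makes the following argument work is the action of the two additional letters.

\begin{prop}\label{prop:groups}
Let $E$ be an equivalence relation on $X$. If $N_E$ is free, then $E$ has a transversal.
\end{prop}

\begin{proof}
Fix a basis $B$ of $N:=N_E$. For every class $C\in X/E$ we will define an element $x_C\in C$, using only $B$ and $C$.

Regard $C$ as a generator of $F(X/E)$ and let
$$T_C:=\{t\in F(X\cup\{a,b\}):\pi_E(t)=C\}.$$
This is a coset of $N$, so $N$ acts freely and transitively on $T_C$ from the left. Make $T_C$ into a graph by joining $t$ and $\beta t$, for all $t\in T_C$ and $\beta\in B$. For any $t_0\in T_C$, the map $h\mapsto ht_0$ is an isomorphism from the Cayley graph of $N$ with respect to $B$ onto $T_C$. Thus $T_C$ is a tree. Note that its definition does not involve $t_0$.

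Since $\pi_E(a)=1$, the map $t\mapsto ta$ is a permutation of $T_C$. It commutes with left multiplication, so it is an automorphism of the tree. It fixes no vertex as $a\neq1$, and it inverts no edge as $a^2\neq1$. By Lemma~\ref{lem:axis} it has an axis $\Lambda_a$, which it translates by some $m\geq1$. In the same way, $t\mapsto tb$ has an axis $\Lambda_b$, which it translates by some $n\geq1$.

We claim that $\Lambda_a\cap\Lambda_b$ is finite. The intersection of two subtrees is connected, so otherwise it contains a ray. Let $t$ be the initial vertex of this ray, and let $\epsilon,\delta\in\{1,-1\}$ be such that $a^{\epsilon}$ and $b^{\delta}$ translate in the direction of the ray. Then $ta^{\epsilon n}$ and $tb^{\delta m}$ are both the vertex of the ray at distance $mn$ from $t$. So $a^{\epsilon n}=b^{\delta m}$, which is false in a free group.

Let $M_C$ be the set of vertices of $\Lambda_a$ at minimal distance from $\Lambda_b$. If the axes meet, then $M_C=\Lambda_a\cap\Lambda_b$. If they do not, they are joined by a unique shortest path and $M_C$ is a singleton. In both cases $M_C$ is finite and non-empty. Of the two natural linear orders of the path $\Lambda_a$, exactly one satisfies $t<ta$ for all $t\in\Lambda_a$. Let $t_C$ be the least element of $M_C$ in this order.

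Since $\pi_E(t_C)=C$, the reduced word $t_C$ contains a letter $x^{\pm1}$ with $x\in C$. Let $x_C$ be the $x$ in the leftmost such letter. Then $\{x_C:C\in X/E\}$ is a transversal for $E$.
\end{proof}

\begin{remark}
The proof works in $\ZFA$ as well. Applied to the set of pairs $(Y,y)$ with $y\in Y\subseteq\mathbb R$, where two pairs are equivalent if their first coordinates agree, it gives a single group whose freeness yields a well-ordering of $\mathbb R$.
\end{remark}

\subsection{Free algebras}

For algebras there is no tree. Instead we follow the idea of Blass \cite{Blass} and expand a canonically given vector in a basis.

Fix a field $K$, an equivalence relation $E$ on $X$ and one new letter $e$. Let $R$ be the free associative $K$-algebra with unit on $X\cup\{e\}$. For $u\in R$ and a word $w$, let $u_w\in K$ be the coefficient of $w$ in $u$. Let $R_+$ consist of the elements without constant term, and let
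$$J:=\Big\{u\in R_+:\sum_{x\in C}u_x=0\text{ for every }C\in X/E\Big\}.$$
Since $J$ is a subspace of $R_+$ that contains $R_+R_+$, it is an ideal of $R$. Let $L$ be the free Lie algebra over $K$ on $X\cup\{e\}$. Let $\iota\colon L\to R$ be the Lie homomorphism that fixes the letters, where $R$ carries the commutator bracket. Then $H:=\iota^{-1}(J)$ is a subalgebra of $L$.

\begin{prop}\label{prop:algebras}
If $J$ is a free right $R$-module, or $H$ is a free Lie algebra, then the family of $E$-classes has a finite selection.
\end{prop}

\begin{proof}
For $C\in X/E$, define a linear functional on $R$ by $\lambda_C(u):=\sum_{x\in C}u_{xe}$. If $u\in J$ and $v\in R_+$, then
$$\lambda_C(uv)=\Big(\sum_{x\in C}u_x\Big)v_e=0.$$
So $\lambda_C$ vanishes on $JR_+$.

Suppose that $B$ is a basis of the right module $J$. Then $J=\bigoplus_{\beta\in B}\beta R$ and $JR_+=\bigoplus_{\beta\in B}\beta R_+$, so $B$ induces a $K$-basis of $J/JR_+$. For $x,y\in C$ we have $xe\in J$ and $xe-ye=(x-y)e\in JR_+$. Thus the class of $xe$ in $J/JR_+$ depends only on $C$. Let $B_C\subseteq B$ be the finite set of basis elements that occur in its expansion. As $\lambda_C(xe)=1$, there is $\beta\in B_C$ with $\lambda_C(\beta)\neq0$. Hence
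$$S_C:=\{x\in C:\beta_{xe}\neq0\text{ for some }\beta\in B_C\}$$
is finite and non-empty.

Now suppose that $B$ freely generates $H$. Then $B$ induces a $K$-basis of $H/[H,H]$. For $x,y\in C$, the elements $e$, $x-y$ and $[x,e]$ lie in $H$, and $[x,e]-[y,e]=[x-y,e]\in[H,H]$. So the class of $[x,e]$ in $H/[H,H]$ depends only on $C$, and its expansion determines a finite set $B_C\subseteq B$. The functional $\lambda_C\circ\iota$ vanishes on $[H,H]$, because $\iota''[H,H]\subseteq JR_+$, and it has value $1$ at $[x,e]$. We conclude as before, with $\iota(\beta)$ in place of $\beta$.
\end{proof}

\section{Finite selections from symmetries}\label{sec:sel}

Throughout this section, $\langle Y_i:i\in I\rangle$ is a family of pairwise disjoint non-empty sets with union $Z$, and $\Gamma:=F(\{a,b\})$. Let $\Omega:=\Gamma^Z$, with the product of the discrete topologies, and let $\mathbb P$ be the set of finite partial functions from $Z$ to $\Gamma$. The sets $[p]:=\{h\in\Omega:p\subseteq h\}$, for $p\in\mathbb P$, are clopen and form a base. They are non-empty, since we can extend $p$ by the identity of $\Gamma$. Two elements of $\mathbb P$ are \emph{compatible} if they agree on their common domain.

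The group $\sG:=\Gamma^I$ acts on $\Omega$ by $(\gamma h)(y):=\gamma(i)h(y)$, for $y\in Y_i$, and in the same way on $\mathbb P$. For $\delta\in\Gamma$ and $i\in I$, let $\delta^{(i)}\in\sG$ have value $\delta$ at $i$ and value $1$ elsewhere. Note that for $y,z\in Y_i$, the function $h\mapsto h(y)^{-1}h(z)$ is $\sG$-invariant.

Let $A\subseteq\Gamma$ be the set of reduced words whose last letter is $a$ or $a^{-1}$. Then
\begin{equation}\label{eq:paradox}
A\cup Aa=\Gamma,\qquad\text{while }A,\ Ab,\ Ab^2\text{ are pairwise disjoint.}
\end{equation}
We will apply this to measures on copies of $\Gamma$. The idea of obtaining such measures from the Hahn--Banach theorem goes back to Foreman and Wehrung \cite{ForemanWehrung} and Pawlikowski \cite{Pawlikowski}.

\subsection{Incompatible families}

The counting argument in the next lemma is familiar from the theory of intersecting families, see e.g.\ \cite{ErdosLovasz}.

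\begin{lemma}\label{lem:key}
Suppose that $\langle P_i,Q_i:i\in I\rangle$ is a family of subsets of $\mathbb P$ such that for every $i\in I$,
\begin{enumerate}
\item every $p\in P_i$ is incompatible with every $q\in Q_i$,
\item there are $p\in P_i$ and $q\in Q_i$ whose restrictions to $Z\setminus Y_i$ are equal.
\end{enumerate}
Then $\langle Y_i:i\in I\rangle$ has a finite selection.
\end{lemma}

\begin{proof}
Fix an enumeration of $\Gamma$. For $n\geq1$, let $\mathbb P_n$ consist of those $p\in\mathbb P$ with $|p|\leq n$ whose values are among the first $n$ elements of $\Gamma$. Given $i$ and $n$, call $t\in\mathbb P_n$ a \emph{blocker} if it is incompatible with every element of $Q_i\cap\mathbb P_n$. A blocker is \emph{minimal} if no proper subset of it is a blocker.

We show by downward induction on $|s|$ that each $s\in\mathbb P_n$ is contained in only finitely many minimal blockers. If $s$ is a blocker or $|s|=n$, the only candidate is $s$ itself. Otherwise, consider some $q\in Q_i\cap\mathbb P_n$ that is compatible with $s$. Any blocker $t\supseteq s$ disagrees with $q$ at some point $z$, and necessarily $z\in\dom q\setminus\dom s$. There are at most $n^2$ possibilities for $(z,t(z))$, and the inductive assumption applies to each of the sets $s\cup\{(z,t(z))\}$.

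Taking $s=\emptyset$, we see that the union $S_{i,n}$ of the domains of all minimal blockers is finite. Let $p,q$ be as in (2) and let $n$ be so large that $p,q\in\mathbb P_n$. By (1), $p$ is a blocker, so it contains a minimal blocker $t$. Now $t$ disagrees with $q$ at some point, and by (2) this point lies in $Y_i$. Thus $S_{i,n}\cap Y_i\neq\emptyset$ for some $n$. Let $S_i:=S_{i,n}\cap Y_i$ for the least such $n$.
\end{proof}

\subsection{Positive projections}

The group $\sG$ acts on $D:=D(\Omega)$ by vector lattice automorphisms. Let $D_0$ be the sublattice of elements fixed by $\sG$. It contains $\mathbf 1$, and more generally $\mathbf 1_U$ for every $\sG$-invariant clopen set $U$. Automorphisms preserve suprema, so $D_0$ is Dedekind complete by Lemma~\ref{lem:complete}.

\begin{prop}\label{prop:projection}
If there is a positive linear map $T\colon D\to D_0$ that is the identity on $D_0$, then $\langle Y_i:i\in I\rangle$ has a finite selection.
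\end{prop}

\begin{proof}
For $y\in Z$ and $S\subseteq\Gamma$, let $\chi(y,S):=\mathbf 1_{\{h\in\Omega\,:\,h(y)\in S\}}$ and $m(y,S):=T\chi(y,S)\in D_0$. Since $T$ is positive and $T\mathbf 1=\mathbf 1$, \eqref{eq:paradox} gives
\begin{equation}\label{eq:m}
m(y,A)+m(y,Aa)\geq\mathbf 1,\qquad m(y,A)+m(y,Ab)+m(y,Ab^2)\leq\mathbf 1.
\end{equation}
We define
\begin{align*}
P_i&:=\{p\in\mathbb P:\exists y\in Y_i\cap\dom p\ \big(m(y,A\,p(y))\geq 0.45\text{ on }[p]\big)\},\\
Q_i&:=\{q\in\mathbb P:\exists z\in Y_i\cap\dom q\ \big(m(z,A\,q(z))\leq 0.4\text{ on }[q]\big)\},
\end{align*}
and check the two assumptions of Lemma~\ref{lem:key}.

(1): Let $p\in P_i$ and $q\in Q_i$, as witnessed by $y$ and $z$, and suppose that they are compatible. The set
$$U:=\{h\in\Omega:h(y)^{-1}h(z)=p(y)^{-1}q(z)\}$$
is clopen and $\sG$-invariant, and it contains $[p\cup q]$. For $h\in U$ we have $h(y)\in A\,p(y)$ iff $h(z)\in A\,q(z)$. Therefore
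$$\chi(y,A\,p(y))-\chi(z,A\,q(z))\leq\mathbf 1_{\Omega\setminus U}.$$
The right hand side lies in $D_0$, so applying $T$ gives
$$m(y,A\,p(y))-m(z,A\,q(z))\leq\mathbf 1_{\Omega\setminus U}.$$
But on the non-empty open set $[p\cup q]$ the left hand side is at least $0.05$, while the right hand side is $0$. This is a contradiction.

(2): Take any $y\in Y_i$, and take representatives $f_\delta$ of $m(y,A\delta)$ for the four elements $\delta\in\{1,a,b,b^2\}$. As these functions are cliquish, there is $r\in\mathbb P$ with $y\in\dom r$ such that each of them has oscillation at most $0.01$ on $[r]$. By \eqref{eq:m}, outside of a nowhere dense set we have
$$f_1+f_a\geq0.99\qquad\text{and}\qquad f_1+f_b+f_{b^2}\leq1.01.$$
In particular, both inequalities hold at some point of $[r]$. So there are $\delta\in\{1,a\}$ and $\eta\in\{1,b,b^2\}$ such that $m(y,A\delta)\geq0.45$ and $m(y,A\eta)\leq0.4$ on $[r]$. Both $m(y,A\delta)$ and $m(y,A\eta)$ are fixed by $\sG$, so the same inequalities hold on $[\gamma r]$ for every $\gamma\in\sG$. Let
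$$p:=\big(\delta\,r(y)^{-1}\big)^{(i)}r\qquad\text{and}\qquad q:=\big(\eta\,r(y)^{-1}\big)^{(i)}r.$$
Then $p(y)=\delta$ and $q(y)=\eta$, so $p\in P_i$ and $q\in Q_i$. Outside of $Y_i$, both are equal to $r$.

The sets $P_i$ and $Q_i$ were defined from $T$ and $i$ alone, so Lemma~\ref{lem:key} applies.
\end{proof}

\subsection{Generic extensions}

Let $\mathbb B$ be the complete Boolean algebra of regular open subsets of $\Omega$, and let $\mathbb A$ be the complete subalgebra of elements fixed by $\sG$. Every $\mathbb A$-name is also a $\mathbb B$-name, and as such it is fixed by $\sG$. If $G$ is $\mathbb B$-generic over $V$, then $G\cap\mathbb A$ is $\mathbb A$-generic. Forcing with $\mathbb A$ adds a generic labelling of each $Y_i$ that is only determined up to translation. This is close in spirit to the generic partitions of \cite{Monro}.

\begin{lemma}\label{lem:moved}
Suppose that $\langle u_i:i\in I\rangle$ is a family in $\mathbb B$ such that for every $i$ there is $\delta\in\Gamma$ with $\delta^{(i)}u_i\neq u_i$. Then $\langle Y_i:i\in I\rangle$ has a finite selection.
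\end{lemma}

\begin{proof}
Let $P_i:=\{p\in\mathbb P:[p]\leq u_i\}$ and $Q_i:=\{q\in\mathbb P:[q]\leq\neg u_i\}$. Condition (1) of Lemma~\ref{lem:key} is clear. For (2), suppose that $\delta^{(i)}u_i\neq u_i$. Replacing $\delta$ by $\delta^{-1}$ if necessary, we have $\delta^{(i)}u_i\not\leq u_i$. Take $q$ with $[q]\leq\delta^{(i)}u_i\wedge\neg u_i$ and let $p:=(\delta^{-1})^{(i)}q$. Then $p\in P_i$ and $q\in Q_i$ are as required.
\end{proof}

\begin{prop}\label{prop:forcing}
If $\langle Y_i:i\in I\rangle$ has no finite selection, then $\mathbb A$ forces $\neg\AC_2$ and $\neg\HB$.
\end{prop}

\begin{proof}
Let $g\colon Z\to\Gamma$ be the generic function added by $\mathbb B$. Let $g_i$ be its restriction to $Y_i$, with canonical name $\dot g_i$. Then $\delta^{(i)}\dot g_i$ is a name for $\delta^{-1}g_i$.

For $y,z$ in the same set $Y_i$, let $d(y,z):=g(y)^{-1}g(z)$. All Boolean values $\bv{\dot d(y,z)=\delta}$ lie in $\mathbb A$, so $d\in V[G\cap\mathbb A]$. Hence this model contains the family $\langle O_i:i\in I\rangle$, where
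$$O_i:=\{h\colon Y_i\to\Gamma:\forall y,z\in Y_i\ (h(y)^{-1}h(z)=d(y,z))\}.$$
An element of $O_i$ is determined by $d$ and its value at one point. So, whether computed in $V[G\cap\mathbb A]$ or in $V[G]$, $O_i$ is the set $\{\delta g_i:\delta\in\Gamma\}$, on which $\Gamma$ acts freely and transitively.

Let $\Gamma_0\leq\Gamma$ be the subgroup of words of even length. Each $O_i$ splits into two $\Gamma_0$-orbits. If $\mathbb A$ does not force $\neg\AC_2$, there are a non-zero $c\in\mathbb A$ and an $\mathbb A$-name $\dot\tau$ such that $c$ forces that $\dot\tau(i)$ is one of these two orbits, for every $i$. Computing Boolean values in $\mathbb B$, let
$$u_i:=c\wedge\bv{\dot g_i\in\dot\tau(i)}.$$
The functions $g_i$ and $a^{-1}g_i$ lie in different $\Gamma_0$-orbits, and $c$ and $\dot\tau$ are fixed by $\sG$. Thus $a^{(i)}u_i=c\wedge\neg u_i$, which differs from $u_i$ as $c\neq0$. By Lemma~\ref{lem:moved} there is a finite selection, contrary to our assumption.

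Next, suppose that $\HB$ holds in $V[G\cap\mathbb A]$. In that model, apply it to the sublinear functional $f\mapsto\sum_i\sup f_i$ on the algebraic direct sum $\bigoplus_{i\in I}\ell^\infty(O_i)$. Restricting the resulting linear functional to the summands gives a family $\langle\mu_i:i\in I\rangle$ of finitely additive probability measures, where $\mu_i$ is defined on all subsets of $O_i$ in $V[G\cap\mathbb A]$. These include the sets $Ah=\{\delta h:\delta\in A\}$, for $h\in O_i$.

So if $\mathbb A$ does not force $\neg\HB$, there are a non-zero $c\in\mathbb A$ and an $\mathbb A$-name $\dot\mu$ that $c$ forces to be such a family. Let
$$u_i:=c\wedge\bv{\dot\mu_i(A\dot g_i)>2/5}.$$
Then $\delta^{(i)}u_i=c\wedge\bv{\dot\mu_i(A\delta^{-1}\dot g_i)>2/5}$. Suppose that this equals $u_i$ for all $\delta\in\Gamma$. Then $c$ forces that $\mu_i(A\delta g_i)>2/5$ holds either for all $\delta$ or for none. By \eqref{eq:paradox} both are impossible, since one of the sets $Ag_i$, $Aag_i$ has measure at least $1/2$, and one of $Ag_i$, $Abg_i$, $Ab^2g_i$ has measure at most $1/3$. So Lemma~\ref{lem:moved} applies and we reach the same contradiction.
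\end{proof}

\section{Main results}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
That (1) implies (2) follows from Lemma~\ref{lem:upper}, and (2) trivially implies (3). If (3) holds, then every group $N_E$ is free. By Proposition~\ref{prop:groups} every equivalence relation has a transversal, which is (1).

That (1) implies (4) and (5) is the content of \cite{Shirshov,Witt} and \cite{Cohn}. Conversely, each of (4) and (5) implies $\MC$ by Proposition~\ref{prop:algebras}, and hence $\AC$ by Theorem~\ref{thm:mc}.
\end{proof}

For the next proof, note that $F(\mathbb R)$ is a countable disjoint union of explicitly given Borel subsets of finite powers of $\mathbb R$. So $\ZF$ provides Borel bijections of both $F(\mathbb R)$ and $\mathbb R\cup\{a,b\}$ with $\mathbb R$. In particular, we may regard $N_E$ as a subgroup of $F(\mathbb R)$ when $E$ is an equivalence relation on $\mathbb R$.

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
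(1): One direction is Proposition~\ref{prop:groups}. Conversely, if $S$ is a transversal for $E$, then $\pi_E$ maps $F(S)$ isomorphically onto $F(X/E)$. So the reduced words over $S$ form a Schreier transversal for $N_E$, and Lemma~\ref{lem:schreier} applies.

(2): If all subgroups of $F(\mathbb R)$ are free, then $\SP(\mathbb R)$ follows from (1). Conversely, $\SP(\mathbb R)$ gives a transversal for $\sim_H$ whenever $H\leq F(\mathbb R)$, and we apply Lemma~\ref{lem:upper}.

(3): Let $x\mathrel{E}y$ iff $x-y\in\mathbb Q$. Whether a word lies in $N_E$ depends only on its signs, on the positions of $a$ and $b$, and on which pairs of its remaining letters are $E$-related. So $N_E$ is Borel, and we apply (1).

(4): If $H\leq F(\mathbb R)$ is projective, then so is $\sim_H$. Thus in the model of Theorem~\ref{thm:schilhan}, $H$ is free by Lemma~\ref{lem:upper}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main3}]
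That (1) implies (2) is Kantorovich's theorem \cite{Kantorovich}. To derive (3) from (2), let $T_0$ be the given operator and use $\rho(w):=\|T_0\|\,\|w\|\,\mathbf 1$.

Assume (3). Let $\langle Y_i:i\in I\rangle$ be pairwise disjoint non-empty sets and let $D_0\subseteq D$ be as in Section~\ref{sec:sel}. Both lattices have the strong unit $\mathbf 1$, so $D_0$ is a normed subspace of $D$. By (3), the identity on $D_0$ extends to a linear map $T\colon D\to D_0$ of norm $1$.

This map is positive. Namely, if $0\leq d\leq r\mathbf 1$, then $\|r\mathbf 1-d\|\leq r$. So $r\mathbf 1-Td=T(r\mathbf 1-d)\leq r\mathbf 1$, and $Td\geq0$. By Proposition~\ref{prop:projection} the family has a finite selection. Thus $\MC$ holds, and (1) follows from Theorem~\ref{thm:mc}.
\end{proof}

\begin{remark}
Unlike for groups, Foundation cannot be avoided here: in $\ZFA$, items (2) and (3) of Theorem~\ref{thm:main3} are equivalent to $\MC$. We have just derived $\MC$ from them. For the converse, the averaging argument that Morillon \cite{Morillon} gives in the scalar case carries over. Under $\MC$, the space $W$ is the union of a well-ordered family of finite sets, and we extend over these one at a time. A dominated map $T_0$ on $W_0$ has a canonical dominated extension to one more vector $w\notin W_0$, with value $\sup_{v\in W_0}(T_0v-\rho(v-w))$. To extend over a finite set, we do this along each of its enumerations and take the average.
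\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main4}]
If $\AC$ fails, then by Theorem~\ref{thm:mc} some family of pairwise disjoint non-empty sets has no finite selection, and Proposition~\ref{prop:forcing} provides the algebra. If $\AC$ holds, then it holds in every generic extension, and so do $\AC_2$ and $\HB$.
\end{proof}

\section{Open problems}

The family of pairs in Proposition~\ref{prop:forcing} is indexed by a set that need not be well-orderable. So our argument does not decide whether countable choice can always be destroyed.

\begin{quest}
Suppose that countable choice, or $\DC$, holds in every generic extension. Does $\AC$ hold?
\end{quest}

\begin{quest}
Do items (4) and (5) of Theorem~\ref{thm:main1}, for a fixed field, imply $\AC$ in $\ZFA$?
\end{quest}

Finally, one may restrict the Nielsen--Schreier theorem to particular subgroups. If $X$ is linearly ordered, then the words $x_1^{n_1}\cdots x_k^{n_k}$ with $x_1<\dots<x_k$ form a Schreier transversal for the commutator subgroup of $F(X)$, so this subgroup is free. On the other hand, its freeness is not provable without some choice \cite{Lauchli}.

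\begin{quest}
Suppose that the commutator subgroup of every free group is free. Can every set be linearly ordered?
\end{quest}

\end{document}
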